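\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ab}{\mathfrak{a}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\vol}{\operatorname{vol}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\title{Sub-Finsler walls and the growth series of nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a group of polynomial growth whose growth series is rational for every finite generating set is virtually $\Z^d$ or virtually $H(\Z)\times\Z^d$, where $H(\Z)$ is the Heisenberg group. Every other group of polynomial growth has a generating set with transcendental growth series, and so does an index-two extension of $H(\Z)$. The method is to prescribe one wall of the sphere, which is the cone of a Busemann point, and to recover its size from the growth series of two nearby generating sets.
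\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Describing word metrics on nilpotent groups}

Seen from far away, a word metric on a nilpotent group becomes a polyhedral sub-Finsler metric on a Carnot group \cite{pansu}. Much of the later work on these groups asks how much of the word metric can be recovered from this limit, and whether the answer can be written down in finite terms.

The model case is the Heisenberg group. Duchin and Mooney \cite{DM} cut the unit sphere of a polygonal metric into finitely many panels, which form a ceiling, a basement and vertical walls. Fisher and Nicolussi Golo \cite{FNG} blew up these panels and their seams to compute the horofunction boundary. Its Busemann points come from the walls, which are swept out by geodesics whose directions stay in one edge of the polygon. Duchin and Shapiro \cite{DS} carried the panels over to the lattice $H(\Z)$ and proved that its growth series is rational for every finite generating set. A group with this property is called \emph{pan-rational}.

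Pan-rationality is a precise test of whether such a finite description can exist for other groups. Hyperbolic groups pass it, by the method of Cannon \cite{cannon}, and so do virtually abelian groups, by a theorem of Benson \cite{benson}. Stoll \cite{stoll} found nilpotent groups that fail it: the step-two groups with infinite cyclic commutator subgroup whose commutator form has rank at least four. Duchin and Shapiro asked which nilpotent groups are pan-rational, mentioning the free nilpotent groups in particular. They also suggested that their theorem should extend to groups that are virtually $H(\Z)\times\Z^d$. As far as we know, the question has remained open in step at least three, and in step two when the commutator subgroup has rank at least two.

We settle all of these cases: \emph{a pan-rational group of polynomial growth is virtually $\Z^d$ or virtually $H(\Z)\times\Z^d$.} Any other group of polynomial growth has a generating set whose growth series has the unit circle as a natural boundary. We also show that this happens in an index-two extension of $H(\Z)$, so pan-rationality is not a commensurability invariant.

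The obstacle is that the sub-Finsler ball of a general Carnot group cannot be computed, and neither can its volume. We never compute it. Instead we build two generating sets whose balls agree everywhere except on one wall and its opposite. The wall can be placed inside a small subgroup of our choice, where it can be measured.

Several of the ingredients have earlier sources. Detecting transcendence by an irrational leading coefficient is Stoll's idea. Generating sets that differ by central elements along a face appear in Breuillard and Le Donne \cite{BLD}, for another purpose. The extension of $H(\Z)$ that we use is due to Bishop and Elder \cite{BE}, and Bodart \cite{bodart} drew a Diophantine count from its paths with few turns to study its Green series. The link between positive words and nontransitive dice is taken from Abels and Vinberg \cite{AV} and Podobryaev \cite{podobryaev}.

\subsection{Outline of paper}

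Background is collected in \S\ref{sec:prelim}. In \S\ref{sec:walls} we construct walls in an arbitrary group of polynomial growth and prove the comparison formula, Proposition~\ref{prop:compare}. Its first application is Theorem~\ref{thm:heis} in \S\ref{sec:heis}, on the extension of the Heisenberg group.

The main result is Theorem~\ref{thm:main} in \S\ref{sec:main}. A lemma on Lie algebras reduces it to four model walls. One of them counts values of a binary quadratic form, and the other three have volumes involving $\log 2$, $\log(\sqrt5-1)$ and $\log\frac98$. In \S\ref{sec:boundary} we identify walls with cones of Busemann points, and deduce that every infinite group of polynomial growth has a Cayley graph with a finite orbit in its horofunction boundary.

Our condition is a necessary one. We do not decide whether $H(\Z)\times\Z^d$ is pan-rational for $d\ge1$, and we do not classify the pan-rational groups commensurable with $H(\Z)\times\Z^d$. The proof produces two explicit generating sets and shows that at least one has transcendental growth, without saying which.

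\section{Preliminaries on nilpotent groups and growth series}\label{sec:prelim}

\subsection{Groups of polynomial growth}

Throughout, $G$ is an infinite finitely generated group of polynomial growth. By Gromov's theorem \cite{gromov}, it has a torsion-free nilpotent normal subgroup $N$ of finite index. Let $\n$ be the rational Mal'cev Lie algebra of $N$, so that $N\subset\exp\n$. The group $G$ is virtually abelian if and only if $\n$ is abelian. It is virtually $H(\Z)\times\Z^d$ if and only if $\n\cong\h\oplus\Q^d$, where $\h$ is the three-dimensional Heisenberg algebra. We use two standard facts, for which see \cite{segal}.

\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} If $N_1\le N$ has finite index and $X_1,\dots,X_r\in\n$, then there is an integer $k\ge1$ with $\exp(\Z kX_1+\dots+\Z kX_r)\subset N_1$.
\item\label{N2} $N$ is residually a finite $2$-group. Hence for each $z\in N\setminus\{1\}$ there is a finite-index subgroup $N_1\le N$, normal in $G$, such that the order of $z$ in $N/N_1$ is divisible by $32$.
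\end{enumerate}

Put $V=(\n/[\n,\n])\otimes\R$, and write $\pi$ for both projections $\n\to V$ and $N\to V$. Conjugation gives a linear action of $G$ on $V$, which factors through $G/N$. Fix an invariant scalar product on $V$ that is rational on $\pi(\n)$. Since $H^2(G/N,V)=0$, the homomorphism $\pi$ extends to a cocycle
\[
\beta:G\to V,\qquad \beta(gg')=\beta(g)+g\beta(g').
\]

\subsection{Growth series}

Generating sets are finite and symmetric and contain $1$. Thus $S^n$ is the ball of radius $n$ for the word length $|\cdot|_S$, and the \emph{growth series} is $\sum_{n\ge0}|S^n|x^n$. Counting spheres instead of balls multiplies it by $1-x$.

By the P\'olya--Carlson theorem \cite{carlson}, a power series with integer coefficients and radius of convergence $1$ either is rational or has the unit circle as a natural boundary. In the second case it is transcendental, and it satisfies no nontrivial linear differential equation with polynomial coefficients. So it will be enough to disprove rationality.

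\begin{lemma}\label{lem:irrational}
Let $(a_n)$ be a sequence of integers and $k\ge1$ an integer. The series $\sum a_nx^n$ is not rational in either of the following cases:
\begin{enumerate}[label=(\roman*)]
\item $a_n\sim cn^k$ with $c$ irrational;
\item $a_n=o(n^k)$ and $a_n/n^{k-1}\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose it is rational. By Fatou's lemma the reciprocals of its poles are algebraic integers. They and their conjugates have modulus at most $1$, so they are roots of unity. Hence, for large $n$, the term $a_n$ is given on each residue class of some modulus by a polynomial with rational coefficients. This excludes both cases.
\end{proof}

\subsection{Values of binary quadratic forms}

We need two classical facts. In both, $T\to\infty$ and $\epsilon>0$ is arbitrary.
\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} A fixed positive definite integral binary quadratic form takes $o(T)$ values in $[0,T]$ (Landau, Bernays \cite{bernays}), and takes each of them $O(T^\epsilon)$ times.
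\item\label{Q2} There are $o(T^2)$ distinct products of two integers in $[1,T]$ (Erd\H{o}s \cite{erdos}), and each arises in $O(T^\epsilon)$ ways.
\end{enumerate}

\subsection{Horofunctions}

Let $d$ be the word metric of $S$. The \emph{horofunction boundary} consists of the pointwise limits of the functions $x\mapsto d(p,x)-|p|_S$ as $p\to\infty$. The group acts on it by $(g.h)(x)=h(g^{-1}x)-h(g^{-1})$. A limit along a geodesic ray is a \emph{Busemann point}. The \emph{cone} of a horofunction $h$ is the set $\{g:h(g)=-|g|_S\}$.

\section{Walls in Cayley graphs}\label{sec:walls}

Fix a generating set $E_0$ of $G$. In the next three sections our goal is the following conclusion.
\begin{equation}\tag{$*$}\label{goal}
\text{Some generating set containing $E_0$ has a growth series that is not rational.}
\end{equation}

\subsection{Narrow sets}

Let $v\in V$ be a unit vector, $G_v\supset N$ its stabilizer, and
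\[
\ell(g)=\langle\beta(g),v\rangle .
\]
The restriction of $\ell$ to $G_v$ is a homomorphism. The set $\{\pm gv:g\in G\}$ is finite, so we can fix $\eta\in(0,1/4)$ such that
\[
\langle w,v\rangle<1-2\eta\qquad\text{for every }w\neq v\text{ in this set.}
\]
A finite nonempty set $F\subset G_v$ is \emph{narrow at level $L>0$} if
\[
\ell(f)\le L\ \text{ and }\ \|\beta(f)-Lv\|\le\eta L\ \text{ for } f\in F,
\qquad
\|\beta(e)\|\le2\eta L\ \text{ for } e\in E_0 .
\]
When a narrow set is added to the generators, its powers $F^n$ play the role of a wall of the sphere.

\begin{lemma}[Walls]\label{lem:wall}
Let $F$ be narrow at level $L$. Let $E\supset E_0$ be a finite symmetric set on which $\|\beta\|\le2\eta L$, and put $S=E\cup F\cup F^{-1}$. Then $\ell\le nL$ on $S^n$. If $x_1,\dots,x_n\in S$ and $\ell(x_1\cdots x_n)\ge(n-\eta)L$, then every $x_i$ belongs to $F$.
\end{lemma}
\begin{proof}
With $g_i=x_1\cdots x_{i-1}$ we have
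\[
\ell(x_1\cdots x_n)=\sum_{i=1}^n\langle g_i\beta(x_i),v\rangle .
\]
If $x_i\in E$, the $i$-th term is at most $2\eta L<(1-\eta)L$. If $x_i=f^{\pm1}$ with $f\in F$, then $\beta(x_i)$ is within $\eta L$ of $\pm Lv$. When $\pm g_iv=v$ the term equals $\ell(f)\le L$, and otherwise it is less than $(1-\eta)L$.

So every term is at most $L$. If the sum is at least $(n-\eta)L$, every term is at least $(1-\eta)L$. Then no letter lies in $E$, so every $g_i$ fixes $v$, and therefore every sign is $+$.
\end{proof}

\subsection{Comparing two generating sets}

Let $z\ne1$ be a central element of $N$ with $\pi(z)=0$. We will leave gaps in the $z$-direction among the generators of a wall. Any letter from outside the wall will be able to fill them.

\begin{proposition}[Comparison formula]\label{prop:compare}
Let $F_0$ be narrow at level $L$. For each $f\in F_0$ let $J_f\subset J_f'$ be finite nonempty sets of nonnegative integers with the same minimum and the same maximum. Put
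\[
F=\{fz^k:f\in F_0,\ k\in J_f\},\qquad F'=\{fz^k:f\in F_0,\ k\in J'_f\},\qquad D_n=F'^{\,n}\setminus F^n .
\]
Suppose that $\ell\ge(n-\eta)L$ on $D_n$ for all $n\ge1$. Then there are generating sets $S\subset S'$ containing $E_0$ such that
\[
|S'^{\,n}|-|S^n|=2|D_n|\qquad\text{for all }n\ge1 .
\]
In particular, \eqref{goal} holds if $\sum|D_n|x^n$ is not rational.
\end{proposition}
\begin{proof}
Choose $K$ with $J_f'\subset[0,K]$ for all $f$. The conjugates $z_1,\dots,z_r$ of $z$ in $G$ are finite in number and central in $N$. The set
\[
Z=\{z_1^{k_1}\cdots z_r^{k_r}:|k_i|\le K\}
\]
is symmetric and invariant under conjugation, and $\beta$ vanishes on it. Since $J_f+[-K,K]=J_f'+[-K,K]$ as sets of integers,
\begin{equation}\label{eq:absorb}
\{\bar z^{\,k}:k\in J_f\}\,Z=\{\bar z^{\,k}:k\in J'_f\}\,Z\qquad\text{whenever $\bar z$ is conjugate to $z^{\pm1}$.}
\end{equation}
Define
\[
E=(E_0\cup F'F'^{-1}\cup F'^{-1}F')\,Z,\qquad S=E\cup F\cup F^{-1},\qquad S'=E\cup F'\cup F'^{-1}.
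\]
The sets $F$ and $F'$ are narrow, because $\beta(fz^k)=\beta(f)$. The set $E$ is symmetric. For $f,f'\in F'$, the cocycle identity and the fact that $f$ and $f'$ fix $v$ show that $\beta(ff'^{-1})$ and $\beta(f^{-1}f')$ have norm at most $2\eta L$. So Lemma~\ref{lem:wall} applies to $S$.

Consider a word of length $n$ in $S'$ that has a letter in $E$, say in $eZ\subset E$. Suppose that another of its letters is $(fz^k)^{\pm1}$ with $k\in J_f'$. Let the first letter range over $eZ$ and let $k$ range over $J_f'$, keeping the other letters fixed. Moving the powers of $z$ and the elements of $Z$ to the right end, we see that the products so obtained form a set
\[
g\,\{\bar z^{\,k}:k\in J_f'\}\,Z ,
\]
with $g\in G$ and $\bar z$ conjugate to $z^{\pm1}$. By \eqref{eq:absorb} we can change these two letters, without changing the product, so that $k\in J_f$ and the first letter is still in $eZ$. Doing this for each letter of $F'^{\pm1}$ in turn shows that the product lies in $S^n$.

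Next consider a word with no letter in $E$, but with letters from both $F'$ and $F'^{-1}$. Two adjacent letters then have their product in $E$. Replacing them by this product and the letter $1$ brings us back to the previous case. Hence
\[
S'^{\,n}=S^n\cup D_n\cup D_n^{-1}.
\]
By Lemma~\ref{lem:wall}, an element of $D_n\cap S^n$ would lie in $F^n$. So $D_n$ is disjoint from $S^n$, and by symmetry so is $D_n^{-1}$. Finally, $\ell$ is positive on $D_n$ and negative on $D_n^{-1}$.
\end{proof}

\subsection{Two choices of gaps}

Fix $N_1$ as in \ref{N2} for the element $z$. The first choice of gaps detects the size of the whole wall.

\begin{corollary}\label{cor:dense}
Let $F_0\subset N_1$ be narrow at level $L$, with $\ell\equiv L$ on $F_0$, and put $F=F_0\{1,z^2\}$. If $|F^n|\sim cn^k$ with $k\ge1$ an integer and $c$ irrational, then \eqref{goal} holds.
\end{corollary}
\begin{proof}
Take $J_f=\{0,2\}$ and $J_f'=\{0,1,2\}$. We have $F^n\subset N_1\langle z^2\rangle$, and this subgroup does not contain $z$. Hence
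\[
D_n=F_0^n\{z,z^3,\dots,z^{2n-1}\}=F_0F^{n-1}z ,
\]
so $|F^{n-1}|\le|D_n|\le|F^n|$. Apply Proposition~\ref{prop:compare} and Lemma~\ref{lem:irrational}(i).
\end{proof}

The second choice detects the words in which one letter occurs a prescribed number of times. Given $a,b\in G$, let $W_i(n)$ be the set of elements represented by positive words of length $n$ in $a$ and $b$ with exactly $i$ letters $b$.

\begin{corollary}\label{cor:sparse}
Let $j\in\{3,4\}$ and let $\{a,b\}$ be narrow at level $L$. Suppose that:
\begin{enumerate}[label=(\roman*)]
\item $\ell(a)=L$ and $j(L-\ell(b))\le\eta L$;
\item $aza^{-1}=z$, $bzb^{-1}=z^{\pm1}$, and $\langle a,b\rangle\cap N\subset N_1$;
\item for each $n$, the sets $W_i(n)\langle z\rangle$ are pairwise disjoint;
\item $|W_j(n)|=o(n^j)$ and $|W_j(n)|/n^{j-1}\to\infty$.
\end{enumerate}
Then \eqref{goal} holds.
\end{corollary}
\begin{proof}
Take $J_a=J_a'=\{0\}$ and
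\[
J_b=J=\{0,1,j+2,j+3\},\qquad J_b'=J'=\{0,1,\dots,j+3\}.
\]
The $i$-fold sumset $iJ$ is $\{p+(j+2)q:0\le p,q\le i\}$. It equals $iJ'$ when $i>j$, whereas $j+1\in jJ'\setminus jJ$.

Both $J$ and $J'$ are invariant under $k\mapsto j+3-k$. So by (ii) there are integers $s_i$ with
\[
F^n=\bigcup_iW_i(n)\{z^{k-s_i}:k\in iJ\},\qquad F'^{\,n}=\bigcup_iW_i(n)\{z^{k-s_i}:k\in iJ'\},
\]
and by (iii) these unions are disjoint. Thus only the terms with $i\le j$ contribute to $D_n$, and (i) gives $\ell\ge(n-\eta)L$ on $D_n$.

For $i\le j$ we have $iJ'\subset[0,28]$. If $gz^k=g'z^{k'}$ with $g,g'\in W_i(n)$, then $z^{k-k'}\in N_1$ by (ii), so $32$ divides $k-k'$. Therefore
\[
|D_n|=\sum_{i\le j}|iJ'\setminus iJ|\,|W_i(n)|=|jJ'\setminus jJ|\,|W_j(n)|+O(n^{j-1}).
\]
Apply Proposition~\ref{prop:compare} and Lemma~\ref{lem:irrational}(ii).
\end{proof}

\section{An extension of the Heisenberg group}\label{sec:heis}

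Let $H(\Z)=\langle\exp X,\exp Y\rangle$, and let $t$ be the automorphism of order two that exchanges $X$ and $Y$.

\begin{theorem}\label{thm:heis}
For every $d\ge0$, the group $G=(H(\Z)\rtimes\langle t\rangle)\times\Z^d$ has a generating set whose growth series has the unit circle as a natural boundary.
\end{theorem}
\begin{proof}
Take $N=H(\Z)\times\Z^d$, $\beta(gt)=\beta(g)=\pi(g)$ for $g\in N$, and $z=\exp[X,Y]$. Then $tzt=z^{-1}$. Choose $N_1$ by \ref{N2}. By \ref{N1} there is $k$ such that $A=k(X+Y)$ and $B=k(X-Y)$ satisfy $\exp(\Z A+\Z B)\subset N_1$. Since $t$ fixes $A$ and negates $B$, the vectors $\pi(A)$ and $\pi(B)$ are orthogonal. Let $v=\pi(A)/\|\pi(A)\|$, so that $G_v=G$. For a large integer $m$, put
\[
a=\exp(mA+B),\qquad b=\exp((m-1)A)\,t,\qquad L=m\|\pi(A)\| .
\]
Then $\{a,b\}$ is narrow and satisfies conditions (i) and (ii) of Corollary~\ref{cor:sparse} with $j=3$. Condition (iii) holds because $\ell=nL-i\|\pi(A)\|$ on $W_i(n)\langle z\rangle$.

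For (iv), put $U_\pm=mA\pm B$ and $U_0=(m-1)A$. An element of $W_3(n)$ has the form
\[
a^{i_0}ba^{i_1}ba^{i_2}ba^{i_3}=e^{i_0U_+}e^{U_0}e^{i_1U_-}e^{U_0}e^{i_2U_+}e^{U_0}e^{i_3U_-}\,t,\qquad i_0+i_1+i_2+i_3=n-3 .
\]
Let $p=i_0+i_2$ and $q=i_1+i_3=n-3-p$. In the logarithm of the product of the seven exponentials, the coefficient of $A$ depends only on $n$, and the coefficient of $B$ is $p-q$. The coefficient of $[A,B]$ is
\[
-m(pq-2i_1i_2)+\frac{m-1}{2}\bigl(4i_1+4i_2-3(n-3)\bigr).
\]
This is $\frac2m(mi_1+m-1)(mi_2+m-1)$ plus a function of $p$ and $n$. So the elements of $W_3(n)$ correspond bijectively to the pairs
\[
\bigl(p,\ (mi_1+m-1)(mi_2+m-1)\bigr)
\]
that occur. By \ref{Q2} there are $o(n^3)$ such pairs, and each comes from $O(n^\epsilon)$ of the $\binom n3$ words. This proves (iv).
\end{proof}

\section{Growth series of groups of polynomial growth}\label{sec:main}

\subsection{Four model subalgebras}

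We first find the small subgroups that will carry our walls.

\begin{lemma}\label{lem:models}
Suppose that $\n$ is neither abelian nor isomorphic to any $\h\oplus\Q^d$. Then $\n$ has a subalgebra $\g$ of one of the following types.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} $\g$ has step three and is generated by $A,B_1$, with $[A,[A,B_1]]\neq0$.
\item\label{M2} $\g$ has step two and is generated by $A,B_1,B_2$, where $[B_1,B_2]=0$ and $[A,B_1],[A,B_2]$ are linearly independent.
\item\label{M3} $\g$ is the free step-two algebra on $A,B_1,B_2$.
\item\label{M4} $\g$ has step two and is generated by $A,B_1,B_2,B_3$, where $[A,B_1]=[B_2,B_3]\neq0$ and the other pairs of generators commute.
\end{enumerate}
Moreover, $\pi(A)$ is nonzero and orthogonal to every $\pi(B_i)$. In the last three cases $[\g,\g]$ contains a nonzero central element of $\n$.
\end{lemma}
\begin{proof}
We use the elementary fact that, in a linear space of operators of rank at most one, the nonzero operators all have the same image or all have the same kernel.

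The orthogonality can be arranged at the end. In \ref{M1} and \ref{M3} it is enough to have $\pi(A)\ne0$, since we may subtract multiples of $A$ from the $B_i$. In \ref{M2} it is enough that $\pi(A)$ lie outside the span of $\pi(B_1)$ and $\pi(B_2)$, since we may subtract a combination of $B_1$ and $B_2$ from $A$.

\emph{Step two.} Suppose that some $\ad_A$ has rank at least two, and choose $B_1,B_2$ with $[A,B_1],[A,B_2]$ independent. Then $A,B_1,B_2$ are independent modulo the center, hence in $V$. If $[B_1,B_2]$ is independent of the other two brackets, we have \ref{M3}. Otherwise $[B_1,B_2]=c_1[A,B_1]+c_2[A,B_2]$, and the elements $B_1-c_2A$ and $B_2+c_1A$ commute. This gives \ref{M2}.

Now suppose that every $\ad_A$ has rank at most one. A common kernel would be a central hyperplane, which is impossible, so $[\n,\n]$ is a line. The bracket is then an alternating form, of rank at least four because $\n\not\cong\h\oplus\Q^d$. Choose a four-dimensional subspace $W$ on which it is nondegenerate, and a nonzero $A\in W$. The projection $\pi$ is injective on $W$. Let $W_0\subset W$ be the hyperplane of elements whose projection is orthogonal to $\pi(A)$, and let $B_1$ span the radical of the form on $W_0$. Then $[A,B_1]\ne0$. A suitably scaled basis $B_2,B_3$ of $\{B\in W_0:[A,B]=0\}$ gives \ref{M4}.

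\emph{Step at least three.} Let $\ab$ be a maximal abelian ideal. It equals its own centralizer, and $\n'=\ab+[\n,\n]$ is a proper subspace of $\n$. Write $T_A$ for the restriction of $\ad_A$ to $\ab$. Each of the conditions $T_A^2\neq0$ and $\operatorname{rank}T_A\ge2$ is Zariski open. So if one of them holds for some $A$, it holds for some $A\notin\n'$.

If $T_A^2\neq0$ with $A\notin\n'$, choose $B_1\in\ab$ with $T_A^2B_1\neq0$ and $T_A^3B_1=0$. This gives \ref{M1}. We may therefore assume that $T_A^2=0$ for all $A$. Polarizing, we get $T_XT_A=-T_AT_X$, so the image of each $T_A$ is an ideal of $\n$.

If $T_A$ has rank at least two with $A\notin\n'$, its image meets the center of $\n$, as every nonzero ideal does. Choose $B_1,B_2\in\ab$ with independent images and with $T_AB_1$ central. This gives \ref{M2}.

In the remaining case every $T_A$ has rank at most one and square zero. Whether these operators share their image or their kernel, it follows that $T_XT_Y=0$ for all $X,Y$. Hence $[\n,\n]$ centralizes $\ab$ and is contained in it, and $\n$ has step exactly three. If $[A,[A,B]]$ vanished identically, then $[X,[Y,W]]$ would be alternating, and the Jacobi identity would make it zero. So $[A,[A,B_1]]\neq0$ for some $A,B_1$. Necessarily $A\notin[\n,\n]$, and we have \ref{M1}.
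\end{proof}

\subsection{The theorem}

\begin{theorem}[Pan-rational groups of polynomial growth]\label{thm:main}
Let $G$ be a finitely generated group of polynomial growth that is neither virtually $\Z^d$ nor virtually $H(\Z)\times\Z^d$ for any $d\ge0$. Then every finite subset of $G$ is contained in a finite generating set whose growth series has the unit circle as a natural boundary. In particular, this series is transcendental and $G$ is not pan-rational.
\end{theorem}

The theorem applies to every torsion-free nilpotent group of step at least three, to every nonabelian free nilpotent group other than $H(\Z)$, and to $H(\Z)\times H(\Z)$. Together with Theorem~\ref{thm:heis} and Benson's theorem, it gives a complete answer for commensurability classes.

\begin{corollary}
A finitely generated group of polynomial growth is virtually abelian if and only if every group commensurable with it is pan-rational.
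\end{corollary}

The proof of Theorem~\ref{thm:main} occupies the rest of the section. Let $E_0$ be a generating set containing the given finite subset. We must prove \eqref{goal}.

Take $\g$ from Lemma~\ref{lem:models}. Choose $z\in N\setminus\{1\}$ with $\log z$ central in $\n$ and contained in $[\n,\n]$. In the cases \ref{M2}--\ref{M4}, choose it with $\log z\in[\g,\g]$. Take $N_1$ from \ref{N2}. After multiplying $A$ and the $B_i$ by a common integer, we may assume by \ref{N1} that their integer combinations exponentiate into $N_1$. Put $v=\pi(A)/\|\pi(A)\|$, so that $\ell(\exp B_i)=0$. In what follows $m$ is a fixed integer, large enough for the sets we write down to be narrow.

\subsection{Walls in step three}

\begin{proposition}\label{prop:M1}
In case \ref{M1}, conclusion \eqref{goal} holds.
\end{proposition}
\begin{proof}
Replace $A$ by $mA$, write $B=B_1$, and put $a=\exp A$ and $b=(\exp B)\,a$. Then $\{a,b\}\subset N_1$ is narrow and $\ell(a)=\ell(b)=L$, so conditions (i) and (ii) of Corollary~\ref{cor:sparse} hold.

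Let $C=[A,B]$, $D=[A,C]$ and $D'=[B,C]$. The elements $A,B,C,D$ are linearly independent, and $D,D'$ are central in $\g$. A word of length $n$ whose letters $b$ are in the positions $0\le i_1<\dots<i_j<n$ represents
\[
e^{Y_{i_1}}\cdots e^{Y_{i_j}}\,a^n,\qquad Y_i=e^{i\ad_A}B=B+iC+\tfrac12i^2D .
\]
Since $[Y_i,Y_{i'}]=(i'-i)D'$ is central in $\g$,
\begin{equation}\label{eq:log}
\log\bigl(e^{Y_{i_1}}\cdots e^{Y_{i_j}}\bigr)=jB+\sigma C+\tfrac12\Bigl(\sum_ki_k^2\Bigr)D+\tfrac12\tau D',
\qquad \sigma=\sum_ki_k,\quad \tau=\sum_{k<l}(i_l-i_k).
\end{equation}
If $g\in W_i(n)$ and $g'\in W_{i'}(n)$, then $\log(gg'^{-1})\equiv(i-i')B$ modulo $[\g,\g]$. For $i\neq i'$ this element does not commute with $A$, so $gg'^{-1}\notin\langle z\rangle$. This is condition (iii).

If $D$ and $D'$ are independent, take $j=4$ and $\kappa=0$, and let $P\subset\Q^4$ be the plane $\sigma=\tau=0$. If $D'=\kappa D$, take $j=3$, and let $P\subset\Q^3$ be the plane $\sigma=0$. Decompose $(i_1,\dots,i_j)=w+w'$ with $w\in P$ and $w'\perp P$. In both cases \eqref{eq:log} shows that the group element determines, and is determined by, $w'$ and $\sum i_k^2+\kappa\tau$. Completing the square, we may replace these data by the pair
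\[
\bigl(w',\ \|w-w_0\|^2\bigr)
\]
for a fixed $w_0\in P$.

The vector $w'$ takes $O(n^{j-2})$ values. The vector $w-w_0$ has norm $O(n)$ and lies in a fixed lattice of the rational plane $P$. So a fixed multiple of $\|w-w_0\|^2$ is a value, of size $O(n^2)$, of a fixed positive definite integral binary form. By \ref{Q1} there are $o(n^j)$ pairs, and each comes from $O(n^\epsilon)$ of the $\binom nj$ words. This is condition (iv).
\end{proof}

\subsection{Walls in step two}

In step two the size of a wall is governed by the volume of its sub-Finsler counterpart. Let $\g=\g_1\oplus\g_2$ be a rational Lie algebra of step two with $\g_2=[\g,\g]$, identified with its group by the exponential map. Let $F\subset\g$ be a finite set whose projection $\bar F$ spans $\g_1$ and lies in an affine hyperplane $\{\lambda=1\}$, where $\lambda\in\g_1^*$. A \emph{control} is a step function $u:[0,1]\to\bar F$. Its \emph{endpoint} is
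\[
\int_0^1u(t)\,dt+\frac12\iint_{s<t}[u(s),u(t)]\,ds\,dt .
\]
Let $\Omega$ be the closure of the set of endpoints. It is a compact subset of the hyperplane $\{\lambda=1\}$ of $\g\otimes\R$. We measure volume in this hyperplane with respect to any rational basis, so $\vol\Omega$ is well defined up to a positive rational factor.

The next lemma is the version of Pansu's volume theorem that we need for positive words.

\begin{lemma}\label{lem:volume}
Let $k=\dim\g_1-1+2\dim\g_2$. There is a positive rational number $c$ such that $|F^n|/n^k\to c\vol\Omega$.
\end{lemma}
\begin{proof}
Let $\Gamma=\langle F\rangle$ and $\Gamma_n=\Gamma\cap\{\lambda=n\}$. Let $\delta_r$ be the dilation that multiplies $\g_i$ by $r^i$. The set $\Gamma_n$ projects onto a translate of a fixed lattice in $\ker\lambda\subset\g_1$, and each fiber is a translate of a fixed lattice in $\g_2$. Hence $\delta_{1/n}\Gamma_n$ becomes equidistributed in $\{\lambda=1\}$, with density $cn^k$ for a rational $c>0$.

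Up to an error $O(1/n)$, the points of $\delta_{1/n}F^n$ are the endpoints of the controls that switch only at multiples of $1/n$. So $\delta_{1/n}F^n$ converges to $\Omega$ in the Hausdorff metric. Since $\Omega$ is compact, $\limsup|F^n|/n^k\le c\vol\Omega$.

For the lower bound write $F=\{f_1,\dots,f_r\}$, and let $|\cdot|$ be the word length of $\Gamma$ with respect to $F\cup F^{-1}$. We claim that there is an integer $C$ such that, for every integer $\rho\ge1$, some $p\in\Gamma$ satisfies
\begin{equation}\label{eq:thick}
p\,\{g\in\Gamma_0:|g|\le\rho\}\subset F^{C\rho}.
\end{equation}
Such a $g$ can be written as $\prod f_i^{k_i}\prod_{i<j}[f_i,f_j]^{k_{ij}}$ with $\sum k_i=0$, $|k_i|\le\rho$ and $|k_{ij}|\le\rho^2$. Let $M$ be a large fixed multiple of $\rho$, and put
\[
q=\prod_{i<j}f_i^Mf_j^{2M}f_i^M,\qquad p=f_1^M\cdots f_r^M\,q .
\]
Then
\[
pg=f_1^{M+k_1}\cdots f_r^{M+k_r}\,q\,\prod_{i<j}[f_i,f_j]^{k'_{ij}},\qquad |k'_{ij}|\le\rho^2+C_r\rho M\le2M^2,
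\]
where $C_r$ depends only on $r$. Reordering the letters of the block $f_i^Mf_j^{2M}f_i^M$ multiplies it by any prescribed power of $[f_i,f_j]$ with exponent in $[-2M^2,2M^2]$. So $pg$ is a positive word of the same length as $p$, which proves \eqref{eq:thick}.

Fix a small $\epsilon>0$, and put $\rho=\lfloor\epsilon n\rfloor$ and $n'=n-C\rho$. The word length of $g=g_1+g_2\in\Gamma$ is comparable to $\|g_1\|+\|g_2\|^{1/2}$. By this estimate and the Hausdorff convergence, $\Omega$ has an open neighborhood $U$, depending on $\epsilon$, with the following property. For large $n$, every $x\in\Gamma_{n'}\cap\delta_{n'}U$ equals $gy$ with $y\in F^{n'}$, $g\in\Gamma_0$ and $|g|\le\rho$. Then $px\in F^n$ by \eqref{eq:thick}. Hence $\liminf|F^n|/n^k\ge c(1-C\epsilon)^k\vol\Omega$, and we let $\epsilon\to0$.
\end{proof}

In each of the cases \ref{M2}--\ref{M4}, let $\g_1$ be the span of $A$ and the $B_i$. We will choose a spanning set $\bar F\subset\g_1$ of integer combinations of these elements, all with the same coefficient of $A$, so that $F_0=\exp\bar F$ is narrow. Because $\log z\in\g_2$, the set $F=F_0\{1,z^2\}$ projects onto $\bar F$. By Lemma~\ref{lem:volume} and Corollary~\ref{cor:dense}, conclusion \eqref{goal} follows once we know that $\vol\Omega$ is irrational. Recall that, by Lindemann's theorem, the logarithm of a positive algebraic number other than $1$ is transcendental.

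\subsubsection{A zonoid}

\begin{proposition}\label{prop:M2}
In case \ref{M2}, conclusion \eqref{goal} holds.
\end{proposition}
\begin{proof}
Let $w_1=B_1$, $w_2=B_2$, $w_3=B_1+B_2$ and $w_4=B_1-B_2$, and take
\[
\bar F=\Bigl\{mA+\sum_j\epsilon_jw_j:\epsilon_j\in\{0,1\}\Bigr\}.
\]
The control $u=mA+y$ has endpoint
\[
mA+\int_0^1y(t)\,dt+\frac m2\int_0^1(2t-1)[A,y(t)]\,dt .
\]
So a rational affine change of coordinates takes $\Omega$ to the closure of the set of points $(\int y,\int ty)\in\R^4$. This is the zonoid generated by the vectors $(w_j,tw_j)$, for $1\le j\le4$ and $t\in[0,1]$. By the volume formula for zonoids \cite[\S5.3]{schneider}, its volume is
\[
\frac1{4!}\sum_{j_1,\dots,j_4}\int_{[0,1]^4}\Bigl|\det\bigl((w_{j_i},t_iw_{j_i})\bigr)_{i=1}^4\Bigr|\,dt .
\]
If two indices agree, say $j_1=j_2$, the determinant is an integer multiple of $(t_1-t_2)(t_3-t_4)$, and the integral is rational. The terms with distinct indices contribute
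\[
I=\int_{[0,1]^4}\bigl|(t_3-t_1)(t_4-t_2)+(t_3-t_2)(t_4-t_1)\bigr|\,dt .
\]

Split the cube according to the order of the $t_i$. The polynomial inside the absolute value has constant sign unless the pairs $\{t_1,t_2\}$ and $\{t_3,t_4\}$ interlace, which happens for eight orders. For each of these the integrand is $|x_1x_3-x_2(x_1+x_2+x_3)|$, where $x_1,x_2,x_3$ are the successive gaps between the four points. Integrating out the position of the points and their total spread $s$ gives the factor $\int_0^1(1-s)s^4\,ds=\frac1{30}$. Using $|\xi|=2\xi_+-\xi$, we obtain
\[
I\in\Q+\frac{16}{30}\iint_{\substack{x_1,x_3\ge0\\ x_1+x_3\le1}}\bigl((1+x_1)(1+x_3)-2\bigr)_+\,dx_1\,dx_3 .
\]
With $\xi=1+x_1$, the last integral equals
\[
\int_1^2\frac{(\xi-1)^2(\xi-2)^2}{2\xi}\,d\xi\ \in\ \Q+2\log2 .
\]
Thus $I\in\Q+\frac{16}{15}\log2$, and $\vol\Omega$ is irrational.
\end{proof}

\subsubsection{Three dice}

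Let $T\subset[0,1]^3$ be the set of triples
\[
\bigl(\mathbb P(s_1<s_2),\ \mathbb P(s_2<s_3),\ \mathbb P(s_3<s_1)\bigr),
\]
where $s_1,s_2,s_3$ are independent real random variables that are almost surely distinct. Trybu{\l}a \cite{trybula} proved that $(p_1,p_2,p_3)\in T$ if and only if the inequality
\[
\min(p_1+p_2p_3,\ p_2+p_3p_1,\ p_3+p_1p_2)\le1
\]
holds both for this triple and for $(1-p_1,1-p_2,1-p_3)$. In particular $T$ is closed. Vuksanovic and Hildebrand \cite{VH} computed its volume:
\begin{equation}\label{eq:dice}
\vol T=\frac{11\sqrt5}4-\frac{17}4-6\log(\sqrt5-1)=0.6275\ldots
\end{equation}

\begin{proposition}\label{prop:M3}
In case \ref{M3}, conclusion \eqref{goal} holds.
\end{proposition}
\begin{proof}
Take $\bar F=\{U_1,U_2,U_3\}=\{mA,\ mA+B_1,\ mA+B_2\}$. Suppose that a control spends total time $\alpha_i>0$ at $U_i$. Choose $s_i$ uniformly from the set $\{u=U_i\}$, independently for $i=1,2,3$. With indices modulo $3$ and $p_i=\mathbb P(s_i<s_{i+1})$, the endpoint is
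\[
\sum_i\alpha_iU_i+\sum_i\alpha_i\alpha_{i+1}\bigl(p_i-\tfrac12\bigr)[U_i,U_{i+1}] .
\]
Any three independent variables with disjoint finite ranges give the same probabilities as some control with the prescribed times $\alpha_i$. Such variables give a dense subset of $T$, as one sees by discretizing. So the fiber of $\Omega$ over $\sum\alpha_iU_i$ is a linear image of a translate of $T$, of volume $(\alpha_1\alpha_2\alpha_3)^2\vol T$. Integrating over the simplex shows that $\vol\Omega$ is a positive rational multiple of $\vol T$, which is transcendental by \eqref{eq:dice}.
\end{proof}

\subsubsection{A cycle of four letters}

For nilpotent $G$ of step two with infinite cyclic commutator subgroup, the existence of a transcendental growth series in the last case is due to Stoll \cite{stoll}. We give a different example, which fits inside a wall.

\begin{proposition}\label{prop:M4}
In case \ref{M4}, conclusion \eqref{goal} holds.
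\end{proposition}
\begin{proof}
Let $\bar F$ be the basis
\[
U_1=m^2A,\quad U_2=m^2A+B_1+3mB_2,\quad U_3=m^2A+mB_3,\quad U_4=m^2A-2B_1-4mB_2+mB_3
\]
of $\g_1$, and put $Z_0=m^2[A,B_1]$. With indices modulo $4$,
\[
[U_1,U_3]=[U_2,U_4]=0,\qquad [U_i,U_{i+1}]=c_iZ_0,\qquad (c_1,c_2,c_3,c_4)=(1,2,2,2).
\]
Define $\alpha_i$ and $s_i$ as in the previous proof, and put $\omega_i=c_i\alpha_i\alpha_{i+1}$ and $q_i=\mathbb P(s_{i+1}<s_i)$. The coefficient of $Z_0$ in the endpoint is $\frac12\sum\omega_i-\sum\omega_iq_i$.

We cannot have $s_1<s_2<s_3<s_4<s_1$, so $\sum q_i\ge1$ and $\sum\omega_iq_i\ge\min\omega_i$. Equality is attained by running through the four letters once, in cyclic order, from a suitable starting letter. Reversing time changes the sign of the coefficient, and sliding the pieces of a control past one another gives all intermediate values. So the fiber of $\Omega$ over $\sum\alpha_iU_i$ is an interval of length $\sum\omega_i-2\min\omega_i$.

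By homogeneity, it remains to prove the irrationality of
\[
I=\int_{(0,\infty)^4}\min_i\omega_i\ e^{-\alpha_1-\alpha_2-\alpha_3-\alpha_4}\,d\alpha .
\]
Substitute $\alpha_1=X\alpha_3$ and $\alpha_2=Y\alpha_4$, and integrate over $\alpha_3$ and $\alpha_4$. This gives $I=\mathbb E\min(XY,2X,2Y,2)$, where $X$ and $Y$ are independent with density $2(1+x)^{-3}$ on $(0,\infty)$. Put $\xi=\min(X,2)$ and $\xi'=\min(Y,2)$. Then
\[
I=\mathbb E\min(\xi\xi',2)=(\mathbb E\,\xi)^2-\mathbb E(\xi\xi'-2)_+ .
\]
We have $\mathbb P(\xi>x)=(1+x)^{-2}$ for $0\le x<2$, so $\mathbb E\,\xi=\frac23$ and $\mathbb P(\xi=2)=\frac19$. Also $\mathbb E(x\xi'-2)_+$ vanishes for $x\le1$ and equals $\frac{x^2}{x+2}-\frac x3$ for $1\le x\le2$. Hence
\[
I\in\Q-\int_1^2\frac{2x^2\,dx}{(x+2)(x+1)^3} .
\]
The integrand is $\frac8{x+1}-\frac8{x+2}-\frac6{(x+1)^2}+\frac2{(x+1)^3}$, so $I\in\Q-8\log\frac98$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
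By Lemma~\ref{lem:models}, one of Propositions~\ref{prop:M1}, \ref{prop:M2}, \ref{prop:M3} and~\ref{prop:M4} applies. So some generating set containing $E_0$ has a growth series that is not rational. The P\'olya--Carlson theorem gives the natural boundary.
\end{proof}

\section{Walls and the action on the boundary}\label{sec:boundary}

For polygonal metrics on the real Heisenberg group, each wall of the sphere gives a Busemann point that is fixed by the group \cite[\S6]{FNG}. Walsh \cite{walsh} attached a finite orbit to each facet in the Cayley graph of a nilpotent group. His argument applies to the walls of \S\ref{sec:walls}, and it identifies the sets that we have been counting.

\begin{proposition}\label{prop:busemann}
Let $F\subset N$ be narrow at level $L$, with $\ell\equiv L$ on $F$, and let $S$ be as in Lemma~\ref{lem:wall}. There is a Busemann point $h$ of $(G,S)$ that is fixed by $\langle F\rangle$ and whose cone is $\bigcup_{n\ge0}F^n$.
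\end{proposition}
\begin{proof}
Let $M=\bigcup_nF^n$. By Lemma~\ref{lem:wall}, every word in $F$ is geodesic, and every geodesic word for an element of $M$ is a word in $F$. For $p,p'\in M$ we have $pM\cap p'M\neq\emptyset$, since otherwise $p$ and $p'$ would generate a free semigroup. So there is a geodesic ray in $M$ that eventually enters $pM$ for every $p\in M$. Let $h$ be its limit.

The quantity $d(p,x)-|p|_S$ does not increase when $p\in M$ is replaced by an element of $pM$. Therefore
\[
h(x)=\min_{p\in qM}\bigl(d(p,x)-|p|_S\bigr)\qquad\text{for every }q\in M .
\]
Taking $q=f\in F$ gives $h(fx)=h(x)-1$, so $f$ fixes $h$. Taking $q=1$ shows that $h(g)=-|g|_S$ exactly when $g$ lies on a geodesic from $1$ to a point of $M$, that is, when $g\in M$.
\end{proof}

Thus, in the cases \ref{M2}--\ref{M4}, the irrational constant that we detect is the leading coefficient in the growth of the cone of a single Busemann point.

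Ron-George and Yadin \cite{RY} showed that an infinite virtually abelian group has a Cayley graph with a finite orbit in its horofunction boundary. For virtually nilpotent groups they obtained such an orbit in the larger class of Banach metrics. Walls provide one in a Cayley graph.

\begin{corollary}
Every infinite finitely generated group of polynomial growth has a Cayley graph whose horofunction boundary contains a finite orbit of Busemann points.
\end{corollary}
\begin{proof}
Choose $A,B_1,\dots,B_r\in\n$ projecting to an orthogonal basis of $V$, scaled by \ref{N1} so that their integer combinations exponentiate into $N$. Let $v=\pi(A)/\|\pi(A)\|$. For large $m$ the set
\[
F=\{\exp(mA),\ \exp(mA+B_1),\ \dots,\ \exp(mA+B_r)\}
\]
is narrow, and $\ell$ is constant on it. Since $\pi(F)$ spans $V$, the subgroup $\langle F\rangle$ has finite index in $N$, and hence in $G$. Apply Proposition~\ref{prop:busemann} with $E=E_0$.
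\end{proof}

\end{document}
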